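\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\IR}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\bH}{\bar H}
\newcommand{\eps}{\varepsilon}
\newcommand{\pf}{\noindent{\it Proof:}\ }
\newcommand{\epf}{\hfill$\square$\medskip}
\newcommand{\step}[1]{\bigskip\noindent{\bf #1}\par\nopagebreak\smallskip}

\begin{document}

\begin{center}
{\Large\bf Pathwise uniqueness for a three dimensional stochastic\\[1mm] wave equation with H\"older continuous coefficients}
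\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

\noindent{\bf Abstract.} We study systems of stochastic wave equations on $\IR^3$ with a multiplicative Gaussian noise, white in time and with a spatial covariance of Riesz type of order $\beta\in]0,2[$. The coefficients are bounded and $\gamma$-H\"older continuous, and the diffusion matrix is uniformly positive definite. We prove strong existence, pathwise uniqueness, and Lipschitz dependence of the solution on the coefficients in the supremum norm, for \emph{every} $\gamma>0$ if $\beta\ge1$, and for $\gamma>\frac{1-\beta}{2-\beta}$ if $\beta<1$. For each $\beta$ this includes exponents below $\frac12$, where the analogous statement for It\^o equations is false. The proof combines the finite speed of propagation with a conditional integration by parts, and its estimates involve no derivative of the coefficients.
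\medskip

\noindent{\bf AMS Subject Classification}\\
{\sl Primary}: 60H15, 60H50.\\
{\sl Secondary}: 60H07, 60G60, 35L05.

\section{Introduction}

This article deals with the stochastic wave equation
\begin{align}\label{swe}
&\Big(\frac{\partial^2}{\partial t^2}-\Delta\Big)u(t,x)=\sigma\big(u(t,x)\big)\dot F(t,x)+b\big(u(t,x)\big),\\
&u(0,x)=v_0(x),\qquad \frac{\partial u}{\partial t}(0,x)=\tilde v_0(x),\nonumber
\end{align}
on $[0,T]\times\IR^3$. The unknown takes values in $\IR^d$, $d\ge1$, and $\sigma:\IR^d\to\IR^{d\times d}$, $b:\IR^d\to\IR^d$. The $d$ components of $F$ are independent centered Gaussian noises with
$$
E\big(F^i(\psi)^2\big)=\int_0^T\|\psi(s)\|_{\cH}^2\,ds,\qquad \|\psi\|_\cH^2=\int_{\IR^3}|\hat\psi(\xi)|^2\mu(\xi)\,d\xi .
$$
We assume that the spectral density $\mu$ is even and that, for some $\beta\in]0,2[$ and $c,C>0$,
\begin{equation}\label{cov}
c\,(1+|\xi|)^{\beta-3}\le\mu(\xi)\le C|\xi|^{\beta-3},\qquad \xi\in\IR^3 .
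\end{equation}
Examples are the covariances $|x|^{-\beta}$ and $e^{-|x|^2}|x|^{-\beta}$ of \cite{dss,ss}.

Let $G(t)$ be the uniform measure of total mass $t$ on the sphere of radius $t$ centered at the origin. Fix a filtration $(\cF_t)$ to which $F$ is adapted and such that the increments of $F$ after time $t$ are independent of $\cF_t$. A \emph{solution} is a jointly measurable predictable random field $u$ such that for every $(t,x)$, a.s.,
\begin{align}\label{mild}
u(t,x)=\varphi(t,x)&+\int_0^t\!\int_{\IR^3}G(t-s,x-y)\sigma(u(s,y))F(ds,dy)\nonumber\\
&+\int_0^t ds\int_{\IR^3}G(t-s,x-dy)\,b(u(s,y)).
\end{align}
The stochastic integral is that of \cite{dalang,nq}, namely the It\^o integral of the $\cH$-valued process $s\mapsto\sigma(u(s,y))G(t-s,x-dy)$. For \eqref{swe} one takes $\varphi(t)=\frac{d}{dt}G(t)*v_0+G(t)*\tilde v_0$, which is locally H\"older continuous if $v_0\in\mathcal C^2$ and $\tilde v_0$ is locally H\"older continuous. We allow any Borel function $\varphi$.

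For Lipschitz coefficients the equation is well posed \cite{dalang}, and the regularity of its sample paths was determined in \cite{dss}. Locally Lipschitz coefficients of superlinear growth are treated in \cite{mss,ht}. When the coefficients are smooth and $\sigma$ is non-degenerate, $u(t,x)$ has a smooth density \cite{qss,nq}, and Sanz-Sol\'e \cite{ss} showed by integration by parts that this density is H\"older continuous in $(t,x)$. These density estimates depend on derivatives of $\sigma$ and $b$. For diffusions, much of the use of such estimates comes from the fact that they survive for rough coefficients, where they give uniqueness. It is natural to ask whether non-degenerate noise can replace the Lipschitz condition in \eqref{swe} as well.

Our purpose is to show that it can, and in the \emph{pathwise} sense. If $\sigma$ and $b$ are bounded and $\gamma$-H\"older continuous with
$$
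\gamma>\frac{(1-\beta)^+}{2-\beta},
$$
and $\sigma$ is uniformly positive definite, then \eqref{mild} has a unique strong solution, which is a Lipschitz function of $(\sigma,b)$ for the supremum norm (see Theorem \ref{main} in Section \ref{s2}). For $\beta\ge1$ there is no restriction on the H\"older exponent.

For a scalar It\^o equation, pathwise uniqueness holds when $\sigma$ is $\frac12$-H\"older continuous \cite{yw}, and Barlow \cite{barlow} showed that it can fail for any smaller exponent, even if $\sigma$ is bounded away from zero. For the scalar stochastic heat equation, with $\sigma$ allowed to vanish, the Yamada--Watanabe method gives pathwise uniqueness for $\gamma\ge\frac34$ in the case of white noise \cite{mp,lxy}, and for $\gamma>\frac12+\frac\beta4$ in the case of Riesz covariances \cite{mps,rs}. Han \cite{han2} recently obtained uniqueness in law for every $\gamma>0$ for the non-degenerate heat equation in one space dimension. For wave equations, Han \cite{han1} proved uniqueness in law in one space dimension for non-degenerate $\sigma$ and $\gamma>\frac34$, and Masiero and Priola \cite{mapr} proved pathwise uniqueness for additive noise and a H\"older drift. We know of no earlier result on pathwise uniqueness for \eqref{swe} with a diffusion coefficient that is only H\"older continuous.

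Let us describe the proof. We first take smooth coefficients and look for estimates depending only on their H\"older norms. For two solutions write $\sigma(u)-\sigma(v)=\Gamma\,(u-v)$, where $\Gamma$ is an average of $\sigma'$. There is no uniform bound on $\Gamma$, but only averages of $\Gamma\,(u-v)$ over spherical caps enter the equation.

We represent a part of the noise as a superposition of independent balls. Consider those balls that lie along the backward light cone of $(t,y)$, in a thin layer and in a prescribed set of directions. They give $u(t,y)$ a regular conditional density, given the rest of the noise, so that the conditional expectation of $\Gamma(t,y)$ is much smaller than $\Gamma(t,y)$. By the finite speed of propagation, these balls have no influence on two sets of points.
\begin{itemize}
\item They do not affect the points $(t,y')$ lying on one side of $y$. This produces a martingale structure in the \emph{space} variable, which turns the bound on conditional expectations into a bound on spatial averages.
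\item They do not affect the parts of the cone that lie in other directions. This allows us to separate $\Gamma$ from $u-v$, and to integrate by parts without the second Malliavin derivative that appears in the formula of \cite{watanabe} used in \cite{ss}.
\end{itemize}
The first Malliavin derivative is still needed. It solves a linear equation of the same type as $u-v$, and so the argument can be closed by induction on the length of the time interval. Finally, an arbitrary solution, which need not depend causally on the noise, is compared with solutions of the smooth equation restarted at dyadic times.

The principle that averaging along an irregular path makes a rough coefficient behave like a Lipschitz one is due to Davie \cite{davie} and was developed by Catellier and Gubinelli \cite{cg}. It was applied to the diffusion coefficient of equations driven by fractional Brownian motion in \cite{mm}. The comparison with restarted solutions is also in the spirit of \cite{davie}, and our dyadic martingale decomposition is of the kind used in L\^e's stochastic sewing lemma \cite{le}. The decomposition of a Riesz kernel into balls goes back to \cite{fl}.

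We end this section with the representation of the noise. Let $B(w,a)$ be the open ball with center $w$ and radius $a$. By scaling, $\int_0^\infty|\hat 1_{B(0,a)}(\xi)|^2a^{-4-\beta}da$ is a constant multiple of $|\xi|^{\beta-3}$. Hence Plancherel's identity and \eqref{cov} give, for any finite signed measure $\nu$,
\begin{equation}\label{balls}
\|\nu\|_\cH^2\le C\int_0^\infty\frac{da}{a^{4+\beta}}\int_{\IR^3}\nu(B(w,a))^2\,dw .
\end{equation}
The integral over $a<1$ only is at most $C(1+|\xi|)^{\beta-3}$. So, if $m(dw,da)=c_0a^{-4-\beta}1_{]0,1[}(a)\,dw\,da$ with $c_0>0$ small enough, then
$$
\|\nu\|_\cH^2=\int\nu(B(w,a))^2\,m(dw,da)+\|\nu\|_{\cH'}^2,
$$
where $\cH'$ is defined by a non-negative spectral density. Thus $\cH$ embeds isometrically in $L^2(m)\oplus\cH'$. We enlarge the probability space and the filtration by an independent cylindrical Wiener process on the orthogonal complement of $\cH$, for each component. Then
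\begin{equation}\label{decomp}
F(\psi)=\int\Big(\int_{B(w,a)}\psi(s,y)\,dy\Big)W(ds,dw,da)+F'(\psi),
\end{equation}
where $W$ is an $\IR^d$-valued white noise with intensity $ds\,m(dw,da)$, $F'$ is independent of $W$, and the increments of $(W,F')$ after time $t$ are independent of $\cF_t$.

We call a triple $(s,w,a)$ an \emph{atom}. If $\cA$ is a Borel set of atoms with $s>r$, we denote by $\cG_r(\cA)$ the completed $\sigma$-field generated by $\cF_r$, by $F'$ and by the restriction of $W$ to the \emph{complement} of $\cA$. The restriction of $W$ to $\cA$ is independent of $\cG_r(\cA)$.

\section{Main Result}\label{s2}

We write $\|\cdot\|_q$ for the norm of $L^q(P)$. Suprema in $(t,x)$ are over $[0,T]\times\IR^3$.

\begin{theorem}\label{main}
Suppose that:
\begin{itemize}
\item[(a)] the spectral density satisfies \eqref{cov} for some $\beta\in]0,2[$;
\item[(b)] $\sigma$ and $b$ are bounded and $\gamma$-H\"older continuous, with $\frac{(1-\beta)^+}{2-\beta}<\gamma<1$;
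\item[(c)] for some $\sigma_0>0$, $\langle\sigma(v)\xi,\xi\rangle\ge\sigma_0|\xi|^2$ for all $v,\xi\in\IR^d$.
\end{itemize}
Let $\varphi$ be a Borel function and $q\in[2,\infty[$. Then the following statements hold.
\begin{enumerate}
\item Equation \eqref{mild} has a solution $u$ adapted to the natural filtration of $F$. Every solution, for any filtration as above, is a modification of $u$.
\item If $\tilde u$ is any solution with the same $F$ and $\varphi$ and with bounded Borel coefficients $\tilde\sigma,\tilde b$, then
$$
\sup_{t,x}\|u(t,x)-\tilde u(t,x)\|_q\le C\big(\|\sigma-\tilde\sigma\|_\infty+\|b-\tilde b\|_\infty\big).
$$
\item If $\bar u$ is the solution with $\varphi$ replaced by $\bar\varphi$, and $\|\varphi-\bar\varphi\|_\infty\le1$, then
$$
\sup_{t,x}\|u(t,x)-\bar u(t,x)\|_q\le C\|\varphi-\bar\varphi\|_\infty^{1/2}.
$$
\item If $\varphi$ is locally H\"older continuous, then $u$ has a modification with locally H\"older continuous sample paths.
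\end{enumerate}
The constant $C$ depends only on $q,T,d$ and the constants in (a)--(c).
\end{theorem}

For $d=1$, up to changing the sign of $F$, (c) is the assumption $\inf|\sigma|>0$ of \cite{ss}. Uniqueness does not require global bounds.

\begin{corollary}\label{local}
Assume (a). Let $\sigma$ and $b$ be locally $\gamma$-H\"older continuous, with $\gamma$ as in (b), and let $\langle\sigma(v)\xi,\xi\rangle>0$ for all $v$ and all $\xi\ne0$. Then any two solutions of \eqref{mild} with continuous sample paths are indistinguishable.
\end{corollary}

\noindent{\it Proof of Theorem \ref{main}:} Set $H=\frac{2-\beta}{2}$ and $\bH=H+\frac12$. By (b) we can fix $\kappa$ with $1-\gamma<\kappa<1\wedge\frac1{2H}$. Put $\eta=H\kappa$ and $\alpha=\bH(1-\kappa)$. Then
\begin{equation}\label{exps}
\eta<H\wedge\tfrac12,\qquad \bH\kappa<1,\qquad 0<\alpha<\bH\gamma .
\end{equation}
In Steps 1--4, unless otherwise stated, $C$ depends only on $\kappa,T,d$ and the constants in (a)--(c). In particular it does not depend on the order of the moments.

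Write $\Psi=(\sigma,b)$. For a predictable field $Y=(Y^\sigma,Y^b)$ with values in $\IR^{d\times d}\times\IR^d$ and with uniformly bounded moments of every order, set
$$
\cI_r[Y](t,x)=\int_r^t\!\!\int G(t-s,x-y)Y^\sigma(s,y)F(ds,dy)+\int_r^t\! ds\int G(t-s,x-dy)Y^b(s,y).
$$
Equation \eqref{mild} reads $u=\varphi+\cI_0[\Psi(u)]$.

\step{Step 1: averages along arcs}

Let $\|X\|_{p|s}=(E[|X|^p\,|\,\cF_s])^{1/p}$. An \emph{iterated norm} is a functional
$$
N(X)=\Big\|\cdots\big\|\,\|X\|_{p_j|s_j}\big\|_{p_{j-1}|s_{j-1}}\cdots\Big\|_{p_0},\qquad s_1\le\dots\le s_j,\quad 2\le p_0\le\dots\le p_j .
$$
For $j=0$ this is $\|\cdot\|_{p_0}$. Both $N$ and $X\mapsto N(|X|^{1/2})^2$ satisfy Minkowski's integral inequality. One may regard $N$ as assigning the exponent $p_i$ to the time interval starting at $s_i$. Subdividing an interval does not change $N$, and raising an exponent increases it. Consequently, $N$ increases when the times $s_i$ are decreased.

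An \emph{arc} with direction $e\in S^2$ is a curve $y(\ell)=\ell e+y^\perp(\ell)$, $\ell\in\IR$, where $y^\perp:\IR\to e^\perp$ is $1$-Lipschitz. For a random field $Z$ on $\IR^3$ and $\tau>0$, define
$$
[Z]_{N,\tau}=\sup\Big(\frac a\tau\Big)^\eta N\Big(\frac1a\int_I\chi(\ell)Z(y(\ell))\,d\ell\Big).
$$
The supremum is over all arcs, all intervals $I$ of length $a\le\tau$, and all deterministic Borel functions $\chi$ with $|\chi|\le1$. We write $[Z]_{q,\tau}$ when $N=\|\cdot\|_q$. Clearly $[Z]_{N,\tau}\le\sup_yN(Z(y))$. For $\tau'\le\tau$ we have $[Z]_{N,\tau'}\le(\tau/\tau')^\eta[Z]_{N,\tau}$ and, by covering an interval with intervals of length $\tau'$,
\begin{equation}\label{scale1}
[Z]_{N,\tau}\le2[Z]_{N,\tau'} .
\end{equation}
Since $\eta<H$, it follows that
\begin{equation}\label{scale2}
L^H[Z]_{N,L}\le2(L\vee\tau)^H[Z]_{N,\tau}\qquad\text{for all }L,\tau>0 .
\end{equation}

\begin{lemma}\label{lint}
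Let $N$ be an iterated norm with largest exponent $p$ and with conditioning times at most $r$. For every Borel set $S\subset[0,T]\times\IR^3$,
$$
N\big(\cI_r[Y1_S](t,x)\big)\le Cp\Big(\int_r^t(t-s)^{2H}\,[Y(s)]_{N,t-s}^2\,ds\Big)^{1/2}.
$$
In particular, $\|\cI_r[Y](t,x)\|_p\le Cp\,(t-r)^{\bH}\sup_{s,y}\|Y(s,y)\|_p$.
\end{lemma}

\pf The indicator can be absorbed in $\chi$, so we omit it. Fix $s$, and let $L=t-s$ and $\nu(dy)=Y(s,y)G(L,x-dy)$. A sphere is the disjoint union of a fixed number of Borel sets, each contained in the graph of a $1$-Lipschitz function over a plane. Such a graph is foliated by arcs, and its area element is at most $\sqrt2$. By Fubini's theorem,
$$
N\big(\nu(B(w,a))\big)\le C\frac{a^2}{L}\Big(\frac La\Big)^\eta[Y(s)]_{N,L}\qquad\text{for }a\le L,
$$
and $N(\nu(B))\le CL[Y(s)]_{N,L}$ for every Borel set $B$. The set of $w$ for which $B(w,a)$ meets the sphere has volume at most $CL^2a$ if $a\le L$, and at most $Ca^3$ otherwise. Thus \eqref{balls} yields
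$$
N(\|\nu\|_\cH)^2\le C[Y(s)]^2_{N,L}\Big(L^{2\eta}\int_0^La^{2H-2\eta-1}da+L^2\int_L^\infty a^{-1-\beta}da\Big)\le CL^{2H}[Y(s)]_{N,L}^2 .
$$
The conditional Burkholder inequality now bounds the stochastic integral. For the pathwise integral use the bound on $N(\nu(\IR^3))$, the inequality $L\le CL^H$, and Schwarz's inequality.\epf

\step{Step 2: consequences of the finite speed of propagation}

Until the end of Step 4 we assume that $\Psi$ is \emph{smooth}, meaning that it satisfies (b), (c) and has bounded derivatives of all orders. The constants will not depend on these derivatives.

Let $\varphi$ be a jointly measurable $\cF_r$-measurable field. By Lemma \ref{lint} and Picard iteration, the equation $u=\varphi+\cI_r[\Psi(u)]$ has a unique solution on $[r,T]\times\IR^3$. We say that $u$ is \emph{issued at time $r$} with datum $\varphi$. It is then also issued at any later time, with another datum. To a pair $(u,v)$ of solutions issued at time $r$ we associate
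$$
\Gamma=\int_0^1\Psi'\big(\vartheta u+(1-\vartheta)v\big)\,d\vartheta,\qquad\text{so that}\quad\Psi(u)-\Psi(v)=\Gamma\,(u-v).
$$

We say that the atom $(s,w,a)$ \emph{reaches} $(t,x)$ if $s\le t$ and $|w-x|<t-s+a$. A field $Y$ on $[r,T]\times\IR^3$ is \emph{causal} if $Y(t,x)$ is $\cG_r(\cA)$-measurable whenever no atom of $\cA$ reaches $(t,x)$. This property persists when $r$ is increased. We shall study the linear equations
\begin{equation}\label{lin}
z=h+\cI_r[\Gamma z+g],
\end{equation}
where $h$ is $\cF_r$-measurable with uniformly bounded moments of every order, and $g=(0,g^b)$ is predictable, causal and bounded by a constant $\bar g$. Again there is a unique solution with uniformly bounded moments.

\begin{lemma}\label{lcaus}
If $Y$ is causal and no atom of $\cA$ reaches a point of $S$, then $\cI_r[Y1_S](t,x)$ is $\cG_r(\cA)$-measurable for every $(t,x)$. The fields $u$, $v$, $\Gamma$ and $z$ are causal.
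\end{lemma}

\pf The field $Y1_S$ is $\cG_r(\cA)$-measurable. If $(s,w,a)\in\cA$, then $\{s\}\times B(w,a)$ does not meet $S$, so in the representation \eqref{decomp} the integrand against $W$ vanishes on $\cA$. This proves the first assertion. An atom that reaches a point of the backward light cone of $(t,x)$ also reaches $(t,x)$. Taking this cone for $S$, we see that $\cI_r$ preserves causality. Hence all Picard iterates are causal.\epf

A \emph{cap} of radius $\theta$ is a set $\Lambda=\{\omega\in S^2:|\omega-e|<\theta\}$ with $e\in S^2$. Fix $(t,y)$. For a cap $\Lambda$ and $0<\rho\le\tau\le t$, let $\cA(\tau,\Lambda,\rho)$ be the set of atoms $(s,w,a)$ such that
$$
t-\tau<s\le t\qquad\text{and}\qquad B(w,a)\subset\{y+R\omega:\ \omega\in\Lambda,\ R>(t-s-\rho)^+\},
$$
and put
$$
\cG(\tau,\Lambda,\rho)=\cG_{t-\tau}\big(\cA(\tau,\Lambda,\rho)\big).
$$
This $\sigma$-field increases when $\tau$, $\Lambda$ or $\rho$ decreases. The basic geometric fact is that
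\begin{equation}\label{geom}
\text{no atom of $\cA(\tau,\Lambda,\rho)$ reaches $(t',y')$ if }\ \inf_{\omega\in\Lambda}\big(t-t'+(y-y')\cdot\omega\big)\ge\rho .
\end{equation}
Indeed, any point $x=y+R\omega$ of the ball satisfies $|x-y'|\ge R+(y-y')\cdot\omega>t'-s$.

We use this to dissect the light cone. Set $\theta_n=10^{-n}/4$, $n\ge0$, and let $\Lambda$ have radius $\theta_n$. Partition $S^2$ into finitely many Borel sets $\Sigma$ of diameter at most $\theta_{n+1}$, their number depending only on $n$. For each $\Sigma$ there is a cap $\Lambda_\Sigma\subset\Lambda$ of radius $\theta_{n+1}$ at distance at least $\theta_{n+1}$ from $\Sigma$: of two opposite points at distance $\theta_n/2$ from the center of $\Lambda$, one can serve as its center. For $i\ge0$ put
$$
S_{i,\Sigma}=\{(t-L,y+L\omega'):\ 2^{-i-1}\tau<L\le2^{-i}\tau,\ \omega'\in\Sigma\},\qquad\rho_i=2^{-i-2}\theta_{n+1}^2\,\rho .
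$$
Since $L-L\omega'\cdot\omega=L|\omega-\omega'|^2/2$, \eqref{geom} shows that no atom of $\cA(\tau,\Lambda_\Sigma,\rho_i)$ reaches a point of $S_{i,\Sigma}$.

If $Y$ is causal, then $Y_{i,\Sigma}:=\cI_{t-\tau}[Y1_{S_{i,\Sigma}}](t,y)$ is therefore $\cG(\tau,\Lambda_\Sigma,\rho_i)$-measurable. By Lemma \ref{lint}, these variables sum to $\cI_{t-\tau}[Y](t,y)$ in every $L^p$. Hence, for any bounded random linear map $\Xi$ on $\IR^d$,
\begin{equation}\label{dec}
E\big[\Xi\,\cI_{t-\tau}[Y](t,y)\,\big|\,\cG(\tau,\Lambda,\rho)\big]=\sum_{i,\Sigma}E\Big[E\big[\Xi\,\big|\,\cG(\tau,\Lambda_\Sigma,\rho_i)\big]\,Y_{i,\Sigma}\,\Big|\,\cG(\tau,\Lambda,\rho)\Big].
\end{equation}

\step{Step 3: the linear equation}

We fix the constants
$$
\iota=\frac{\gamma+\kappa-1}2,\qquad K=\Big\lceil\frac2{\iota\alpha}\Big\rceil,\qquad Q=\frac4\alpha,\qquad J=2^{(K+1)Q+1}.
$$
A constant $B_0$, of the same kind as $C$, will be specified at the end of the proof of Lemma \ref{ldouble}. Constants that may depend on $B_0$ are denoted by $C_*$. The number $\eps_0\in]0,1/J]$ is chosen last, small enough in terms of these constants. For $\eps>0$, consider the following property.

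\medskip
\noindent$({\rm D}_\eps)$ {\it For all $p\ge2$ and $\tau>0$ with $\tau p^Q\le\eps$, every $(t,y)$, every pair issued at time $t-\tau$, every cap $\Lambda$ of radius $\theta_1$ and every $\rho\in]0,\tau]$,}
\begin{equation}\label{D}
\big\|E[\Gamma(t,y)\,|\,\cG(\tau,\Lambda,\rho)]\big\|_{p|t-\tau}\le B_0\,\tau^{-\bH\kappa}\Big(\frac\tau\rho\Big)^\eta\qquad a.s.
\end{equation}
By Jensen's inequality, \eqref{D} then holds for larger caps as well.

\begin{lemma}\label{llin}
Assume $({\rm D}_\eps)$ for some $\eps\le\eps_0$. Let $z$ solve \eqref{lin}, let $q\ge2$, and suppose that $0<(t_1-r)q^Q\le2^{-Q}J\eps$. Then
$$
[(\Gamma z)(t_1)]_{q,t_1-r}\le C_*q\,(t_1-r)^{-\bH\kappa}\Big(\sup_{s\in[r,t_1],\,y}\|z(s,y)\|_q+(t_1-r)^2\bar g\Big).
$$
\end{lemma}

\pf We may take $r=0$. H\"older's inequality in \eqref{dec} doubles the order of the moments. We compensate for this by measuring higher moments on shorter time intervals. For $t\in]0,t_1]$ put $p_j=2^jq$, $\tau_j(t)=J^{-j}t$, and
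$$
N_{t,0}=\|\cdot\|_q,\qquad N_{t,j}(X)=N_{t,j-1}\big(\|X\|_{p_j|t-\tau_j(t)}\big),\quad j\ge1 .
$$
By Step 1, $N_{t,j-1}\le N_{t,j}\le N_{s,j}$ for $s\le t$. Since $J\ge2^{Q+1}$,
\begin{equation}\label{small}
\tau_j(t)\,p_j^Q\le2^{1-j}\eps,\qquad j\ge1 .
\end{equation}
Let $Y=\Gamma z+g$ and define
\begin{align*}
U_j&=\sup_{t,y}N_{t,j}(z(t,y)),\qquad M_j=\sup_t\ \tau_j(t)^{\bH\kappa}\,[(\Gamma z)(t)]_{N_{t,j},\tau_j(t)},&&j\ge0,\\
R_j&=\sup_{t,y,S}\ \sup_{0<L\le\tau_j(t)}\Big(\frac{\tau_j(t)}L\Big)^{1/2}N_{t,j}\big(\cI_{t-L}[Y1_S](t,y)\big),&&j\ge1,
\end{align*}
where $t$ ranges over $]0,t_1]$ and $S$ over Borel sets. We claim that
\begin{align}
U_j&\le U_{j-1}+2R_j,&&j\ge1,\label{i1}\\
R_j&\le Cp_j\,\tau_j(t_1)^\alpha M_j+\tau_j(t_1)^2\bar g,&&j\ge1,\label{i2}\\
M_j&\le C_*p_j\,(U_j+R_{j+1}),&&j\ge0.\label{i3}
\end{align}

\noindent{\it Proof of \eqref{i1}.} The variable $z_j^\circ=z(t,y)-\cI_{t-\tau_j(t)}[Y](t,y)$ is $\cF_{t-\tau_j(t)}$-measurable. Hence
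\begin{equation}\label{old}
N_{t,j}(z_j^\circ)=N_{t,j-1}(z_j^\circ)\le U_{j-1}+R_j ,
\end{equation}
and \eqref{i1} follows.

\smallskip
\noindent{\it Proof of \eqref{i2}.} For $s\in[t-\tau_j(t),t]$ we have $\tau_j(t)/2\le\tau_j(s)\le\tau_j(t)$ and $N_{t,j}\le N_{s,j}$. So \eqref{scale2} gives
$$
(t-s)^H[(\Gamma z)(s)]_{N_{t,j},t-s}\le C\tau_j(t)^{H-\bH\kappa}M_j .
$$
Apply Lemma \ref{lint}, and note that $|\cI_{t-L}[g1_S](t,y)|\le L^2\bar g$.

\smallskip
\noindent{\it Proof of \eqref{i3}.} Fix $t$ and write $N=N_{t,j}$, $\tau=\tau_{j+1}(t)$. Then
$$
N(\|X\|_{p_j|t-\tau})=N(X),\qquad N(\|X\|_{2p_j|t-\tau})=N_{t,j+1}(X).
$$
By \eqref{small}, \eqref{D} holds with $p=2p_j$. Let $\Lambda$ be a cap of radius $\theta_0$ and $\rho\le\tau$. Write $z(t,y)=z^\circ_{j+1}+\cI_{t-\tau}[Y](t,y)$, and apply \eqref{dec} with $\Xi=\Gamma(t,y)$. The conditional H\"older inequality gives
$$
\big\|E[(\Gamma z)(t,y)\,|\,\cG(\tau,\Lambda,\rho)]\big\|_{p_j|t-\tau}\le C_*\tau^{-\bH\kappa}\Big(\frac\tau\rho\Big)^\eta\Big(|z_{j+1}^\circ|+\sum_{i,\Sigma}2^{i\eta}\|Y_{i,\Sigma}\|_{2p_j|t-\tau}\Big).
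$$
We have $N_{t,j+1}(Y_{i,\Sigma})\le2^{-i/2}R_{j+1}$ and $\eta<\frac12$. Together with \eqref{old}, this yields
\begin{equation}\label{cond}
N\big(E[(\Gamma z)(t,y)\,|\,\cG(\tau,\Lambda,\rho)]\big)\le V\Big(\frac\tau\rho\Big)^\eta,\qquad V:=C_*\tau^{-\bH\kappa}(U_j+R_{j+1}).
\end{equation}

Now take an arc with direction $e$ and set $Z_\ell=(\Gamma z)(t,y(\ell))$. Let $\cK_\ell$ be generated by $\cF_{t-\tau}$, by $F'$, and by the restriction of $W$ to the atoms that reach $(t,y(\ell'))$ for some $\ell'\le\ell$. Reaching is an open condition in the space variable. Hence, by Lemma \ref{lcaus}, $Z_\ell$ is measurable with respect to $\bigvee_{\ell'<\ell}\cK_{\ell'}$.

Let $\Lambda$ be the cap with center $e$ and radius $\theta_0=\frac14$. For $\omega\in\Lambda$ and $\ell'<\ell$ we have $(y(\ell)-y(\ell'))\cdot\omega\ge(\ell-\ell')/2$. By \eqref{geom}, $\cK_{\ell-2\rho}$ is contained in the $\sigma$-field $\cG(\tau,\Lambda,\rho)$ attached to $(t,y(\ell))$. Therefore \eqref{cond} implies
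\begin{equation}\label{mix}
N\big(E[Z_\ell\,|\,\cK_{\ell'}]\big)\le V(\tau/\rho)^\eta\qquad\text{if }\ell'\le\ell-2\rho,\quad0<\rho\le\tau .
\end{equation}

Consider an interval of length $a\le\tau$, which we write as $[0,a[$ after shifting the parameter. Put $a_k=2^{-k}a$ and $\ell_k=(\lfloor\ell/a_k\rfloor-1)a_k$. Then $\ell_k\uparrow\ell$ and $\ell-\ell_k\ge a_k$. By martingale convergence,
$$
\int_0^a\chi(\ell)Z_\ell\,d\ell=\int_0^a\chi(\ell)E[Z_\ell|\cK_{-a}]\,d\ell+\sum_{k\ge0}\sum_{i=0}^{2^k-1}\Delta_{k,i},
$$
where
$$
\Delta_{k,i}=\int_{ia_k}^{(i+1)a_k}\chi(\ell)\big(E[Z_\ell|\cK_{\ell_{k+1}}]-E[Z_\ell|\cK_{\ell_k}]\big)\,d\ell .
$$
In this integral $\ell_k=(i-1)a_k\le\ell_{k+1}\le ia_k$. So for fixed $k$ the $\Delta_{k,i}$ are martingale differences for the filtration $(\cK_{ia_k})_i$. By \eqref{mix}, $N(\Delta_{k,i})\le CVa_k(\tau/a_k)^\eta$. Burkholder's inequality, conditionally on $\cF_{t-\tau}$, gives
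\begin{equation}\label{sumk}
N\Big(\frac1a\int_0^a\chi(\ell)Z_\ell\,d\ell\Big)\le Cp_jV\Big(\frac\tau a\Big)^\eta\sum_{k\ge0}2^{-k(\frac12-\eta)} .
\end{equation}
Thus $[(\Gamma z)(t)]_{N,\tau}\le Cp_jV$. Since $\tau_j(t)=J\tau$, \eqref{i3} follows from \eqref{scale1}.

\smallskip
\noindent{\it Conclusion.} We first check that $R:=\sum_{j\ge1}R_j$ is finite. Each $U_j$ is finite, and $M_j\le C\|\Psi'\|_\infty U_j$. So \eqref{small}, \eqref{i1} and \eqref{i2} give $U_j\le U_{j-1}+\delta_j(U_j+1)$ for a summable sequence $(\delta_j)$, which depends on $\Psi'$ and $\bar g$. Hence $(U_j)$ is bounded, and $R<\infty$ by \eqref{i2}.

Next, \eqref{i1} gives $U_j+R_{j+1}\le U_0+3R$, and \eqref{small} gives $p_j^2\tau_j(t_1)^\alpha\le(2^{1-j}\eps)^\alpha$. Inserting \eqref{i3} into \eqref{i2} and summing over $j$, we obtain
$$
R\le C_*\eps^\alpha(U_0+3R)+t_1^2\bar g .
$$
For $\eps_0$ small this implies $R\le U_0+2t_1^2\bar g$. The lemma follows from \eqref{i3} with $j=0$.\epf

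\step{Step 4: integration by parts}

We begin with the equation for the derivative of a solution in a deterministic direction.

\begin{lemma}\label{lder}
Assume $({\rm D}_\eps)$ for some $\eps\le\eps_0$, and let $\tau q^Q\le2^{-Q}J\eps$, $q\ge2$. Let $u$ be issued at time $r=t-\tau$ with datum $\varphi$, and let $f$ be a deterministic $\IR^d$-valued Borel function with $|f|\le\tau^{-2}$. Define $\zeta$ and $Y$ by
\begin{equation}\label{zeta}
\zeta=\cI_r\big[\Psi'(u)\zeta+(0,\sigma(u)f)\big],\qquad Y=\Psi'(u)\zeta+\big(0,(\sigma(u)-\sigma(\varphi))f\big).
\end{equation}
Then $\|\cI_{t-L}[Y1_S](t,y)\|_q\le\tau^{\alpha/2}(L/\tau)^{1/2}$ for all $y$, all Borel sets $S$ and all $L\le\tau$.
\end{lemma}

\pf Take $r=0$. By Gronwall's lemma, $U=\sup_{0<s\le\tau,\,x}(\tau/s)^2\|\zeta(s,x)\|_q$ is finite. Lemma \ref{llin}, for the pair $(u,u)$, gives
$$
[(\Psi'(u)\zeta)(s)]_{q,s}\le C_*q\,s^{-\bH\kappa}(s/\tau)^2(U+1),\qquad 0<s\le\tau.
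$$
The right-hand side increases with $s$. By Lemma \ref{lint} and \eqref{scale2}, for $L\le s\le\tau$,
\begin{equation}\label{zp}
\|\cI_{s-L}[\Psi'(u)\zeta1_S](s,x)\|_q\le C_*q^2s^\alpha(L/s)^{1/2}(s/\tau)^2(U+1).
\end{equation}
Moreover $q^2\tau^{\alpha/2}=(q^Q\tau)^{\alpha/2}\le(J\eps_0)^{\alpha/2}$. Taking $L=s$ in \eqref{zp}, we find $U\le C+\frac12(U+1)$ for $\eps_0$ small, so $U\le C$.

Finally, $\|\sigma(u)-\sigma(\varphi)\|_q\le C(q\tau^{\bH})^\gamma\le Cq\tau^\alpha$ on $[0,\tau]\times\IR^3$, by \eqref{exps}. The second term of $Y$ thus contributes at most $Cq\tau^\alpha(L/\tau)^2$. Adding \eqref{zp} with $s=\tau$, and taking $\eps_0$ small, gives the result.\epf

\begin{lemma}\label{ldouble}
For a suitable $B_0$ and every $\eps\le\eps_0$, $({\rm D}_\eps)$ implies $({\rm D}_{2\eps})$.
\end{lemma}

\pf Let $\tau p^Q\le2\eps$ and $q=2^Kp$. By the choice of $J$, $\tau q^Q\le2^{-Q}J\eps$, so Lemma \ref{lder} applies. Let $(u,v)$ be issued at time $r=t-\tau$ with data $(\varphi,\psi)$. Fix $\vartheta\in[0,1]$ and set $X=\vartheta u(t,y)+(1-\vartheta)v(t,y)$. Let $\Phi:\IR^d\to\IR$ be bounded with bounded derivatives of all orders. For $1\le n\le K+1$ define
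$$
\Theta_n=\sup\Big(\frac\rho\tau\Big)^\eta\big\|E[\Phi'(X)\,|\,\cG(\tau,\Lambda,\rho)]\big\|_{2^{n-1}p},
$$
the supremum being over $\rho\le\tau$ and caps $\Lambda$ of radius $\theta_n$. Fix $n\le K$ and such $\rho$ and $\Lambda$, and write $\cG=\cG(\tau,\Lambda,\rho)$.

\smallskip
\noindent{\it Choice of a direction.} Let $\Lambda'$ be the cap concentric with $\Lambda$ of radius $\theta_n/2$. Put $D_s=y+(t-s)\Lambda'$ and $\rho'=\theta_n\rho/100$. The atoms satisfying
$$
\tau/2<t-s<\tau,\qquad2\rho'<a<3\rho',\qquad{\rm dist}(w,D_s)<\rho'
$$
belong to $\cA(\tau,\Lambda,\rho)$, and form a set of $ds\otimes m$ measure at most $C\tau^3\rho'^{\,-2-\beta}$. Let $k$ equal $c\,\tau^{-2}\rho'^{\,\beta}$ on this set and $0$ elsewhere, and put
$$
\tilde k(s,x)=\int k(s,w,a)1_{B(w,a)}(x)\,m(dw,da).
$$
If $c>0$ is a small constant, then $0\le\tilde k\le\tau^{-2}$. Also $\tilde k(s,x)\ge C^{-1}\tau^{-2}$ for $x\in D_s$ and $\tau/2<t-s<\tau$, because all centers $w\in B(x,\rho')$ contribute. Hence
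\begin{equation}\label{k}
\|k\|_{L^2}\le C\tau^{-1/2}\rho^{-H},\qquad\int_r^tds\int\tilde k(s,x)\,G(t-s,y-dx)\ge C^{-1}.
\end{equation}

\noindent{\it The formula.} Let $(e_l)$ be the canonical basis of $\IR^d$. Shifting the component $W^l$ by $\delta k$ adds the drift $\delta\sigma(u)\tilde ke_l$ to the equation. Since $\Psi$ is smooth, Gronwall's lemma shows that the shifted solution equals $u+\delta\zeta+O(\delta^2)$ in every $L^{p'}$, $p'<\infty$, where $\zeta$ is given by \eqref{zeta} with $f=\tilde ke_l$. The same holds for $v$. The derivative of $X$ in this direction is therefore $Ae_l+\cI_r[Y^l](t,y)$. Here $Y^l$ is a convex combination of two causal fields of the form \eqref{zeta}, and
$$
A=\int_r^tds\int\big(\vartheta\sigma(\varphi)+(1-\vartheta)\sigma(\psi)\big)(s,x)\,\tilde k(s,x)\,G(t-s,y-dx).
$$
The matrix $A$ is $\cF_r$-measurable, and $|A^{-1}|\le C$ by (c) and \eqref{k}. The shift leaves $\cG$-measurable variables unchanged. Differentiating the Cameron--Martin formula at $\delta=0$, we get
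\begin{equation}\label{ibp}
E[\Phi'(X)|\cG]\,Ae_l=E[\Phi(X)W^l(k)|\cG]-E\big[\Phi'(X)\,\cI_r[Y^l](t,y)\,\big|\,\cG\big].
\end{equation}

As $W^l(k)$ is independent of $\cG$, the first term on the right is bounded a.s.\ by $\|\Phi\|_\infty\|k\|_{L^2}$. To the second term we apply \eqref{dec} with $\Xi=\Phi'(X)$, H\"older's inequality and Lemma \ref{lder}, noting that $2^np\le q$. This gives
$$
\|E[\Phi'(X)|\cG]\|_{2^{n-1}p}\le C\|\Phi\|_\infty\tau^{-1/2}\rho^{-H}+C\tau^{\alpha/2}\Big(\frac\tau\rho\Big)^\eta\Theta_{n+1}\sum_{i\ge0}2^{-i(\frac12-\eta)}.
$$
The left-hand side is also at most $\|\Phi'\|_\infty$. Since $(a_1+a_2)\wedge a_3\le a_1^\kappa a_3^{1-\kappa}+a_2$ for non-negative numbers,
$$
\Theta_n\le C\|\Phi\|_\infty^\kappa\|\Phi'\|_\infty^{1-\kappa}\tau^{-\bH\kappa}+C\tau^{\alpha/2}\Theta_{n+1}.
$$
We iterate this $K$ times and use $\Theta_{K+1}\le\|\Phi'\|_\infty$. For caps of radius $\theta_1$ we obtain
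\begin{equation}\label{dens}
\big\|E[\Phi'(X)\,|\,\cG(\tau,\Lambda,\rho)]\big\|_p\le C\Big(\frac\tau\rho\Big)^\eta\Big(\|\Phi\|_\infty^\kappa\|\Phi'\|_\infty^{1-\kappa}\tau^{-\bH\kappa}+\tau^{K\alpha/2}\|\Phi'\|_\infty\Big).
\end{equation}

\noindent{\it Summation over frequencies.} Taking differences of successive mollifications, write $\Psi=\sum_\lambda\Psi_\lambda$, where $\lambda=1,2,4,\dots$ and
$$
\|\Psi_\lambda\|_\infty\le C\lambda^{-\gamma},\qquad\|\Psi_\lambda'\|_\infty\le C\lambda^{1-\gamma}.
$$
The series of derivatives converges uniformly to $\Psi'$, because $\Psi$ is smooth. Apply \eqref{dens} to the components of $\Psi_\lambda$, with $(\tau,\rho)$ replaced by $(\lambda^{-\iota}\tau,\lambda^{-\iota}\rho)$. This is allowed because the pair is also issued at time $t-\lambda^{-\iota}\tau$, and it only enlarges the $\sigma$-field. Using $\bH\kappa<1$ and $\tau\le1$, we find
$$
\big\|E[\Psi_\lambda'(X)\,|\,\cG(\tau,\Lambda,\rho)]\big\|_p\le C\tau^{-\bH\kappa}\Big(\frac\tau\rho\Big)^\eta\big(\lambda^{1-\gamma-\kappa+\iota}+\lambda^{1-\gamma-\iota K\alpha/2}\big).
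$$
The last factor is at most $\lambda^{-\iota}+\lambda^{-\gamma}$. Summing over $\lambda$ and integrating in $\vartheta$ gives
\begin{equation}\label{Dp}
\big\|E[\Gamma(t,y)\,|\,\cG(\tau,\Lambda,\rho)]\big\|_p\le C\tau^{-\bH\kappa}(\tau/\rho)^\eta .
\end{equation}
The hypothesis $({\rm D}_\eps)$ has entered only through Lemma \ref{lder}, whose conclusion contains no constant. So the constant in \eqref{Dp} depends neither on $B_0$ nor on $\eps_0$, and we take it as $B_0$.

It remains to pass to the conditional norm. Let $E_0\in\cF_r$ have positive probability. Replacing $P$ by $P(\cdot\,|E_0)$ affects neither the properties of the noise after time $r$ nor conditional expectations given $\sigma$-fields that contain $\cF_r$. In particular $({\rm D}_\eps)$ remains true after time $r$. Thus \eqref{Dp} holds under every such measure, and this is \eqref{D}.\epf

Since $\Gamma$ is bounded, $({\rm D}_\eps)$ holds trivially for some $\eps>0$ depending on $\|\Psi'\|_\infty$. Finitely many applications of Lemma \ref{ldouble} then give $({\rm D}_{\eps_0})$, and $\eps_0$ does not depend on $\Psi'$. The difference $z=u-v$ solves \eqref{lin} with $g=0$. Lemma \ref{llin} therefore yields the following substitute for the Lipschitz condition. From now on, constants may depend on $q$.

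\begin{proposition}\label{plip}
For each $q\ge2$ there are $T_q,C>0$, independent of the derivatives of the smooth coefficient $\Psi$, with the following property. If $u,v$ are issued at time $r$, if $u-v$ has uniformly bounded moments of every order, and if $0<t-r\le T_q$, then
$$
[\Psi(u(t))-\Psi(v(t))]_{q,t-r}\le C(t-r)^{-\bH\kappa}\sup_{s\in[r,t],\,y}\|u(s,y)-v(s,y)\|_q .
$$
\end{proposition}

\step{Step 5: existence, uniqueness and stability}

In the next statement $v$ is not assumed to be causal, nor even a function of the noise.

\begin{proposition}\label{pcomp}
Let $\Psi$ be smooth, $q\ge2$ and $H_1\in]\bH\kappa,\bH]$. Let $v$ be a predictable field. Suppose that for each $r\in[0,T[$,
$$
v=\varphi^r+\cI_r[\Psi(v)]+\xi^r\qquad\text{on }[r,T]\times\IR^3,
$$
where $\varphi^r$ is $\cF_r$-measurable, $\xi^r$ has uniformly bounded moments of every order, and $\|\xi^r(t,x)\|_q\le\delta(t-r)^{H_1}$. Let $u^r$ be the solution issued at time $r$ with datum $\varphi^r$. Then
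$$
\sup_{t,x}\|v(t,x)-u^0(t,x)\|_q\le C\delta,
$$
where $C$ may depend on $H_1$ but not on the derivatives of $\Psi$.
\end{proposition}

\pf We have
\begin{equation}\label{diff}
v-u^r=\xi^r+\cI_r[\Psi(v)-\Psi(u^r)].
\end{equation}
Let $T_0\le T_q$. As $\Psi$ is bounded and $H_1\le\bH$, Lemma \ref{lint} shows that
$$
M=\sup_{0<t-r\le T_0}\ \sup_x\ (t-r)^{-H_1}\|v(t,x)-u^r(t,x)\|_q<\infty .
$$
Fix $r,t$ with $0<t-r\le T_0$ and put $r_i=t-2^{-i}(t-r)$. Both $u^{r_i}$ and $u^{r_{i+1}}$ are issued at time $r_{i+1}$. On $[r_{i+1},t]$ their difference is at most $2M(t-r_i)^{H_1}$ in $L^q$. By Proposition \ref{plip} and \eqref{scale1},
$$
[\Psi(u^{r_{i+1}}(t))-\Psi(u^{r_i}(t))]_{q,t-r}\le CM(t-r_i)^{H_1-\bH\kappa}.
$$
Furthermore, $u^{r_i}(t,x)\to v(t,x)$ in $L^q$, uniformly in $x$. Summing over $i$, we get
\begin{equation}\label{tele}
[\Psi(v(t))-\Psi(u^r(t))]_{q,t-r}\le CM(t-r)^{H_1-\bH\kappa}.
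\end{equation}
Insert this in \eqref{diff}. Lemma \ref{lint} and \eqref{scale2} give $M\le\delta+CT_0^\alpha M$. We fix $T_0$ so small that $M\le2\delta$.

Let $D(t)=\sup_{s\le t,\,x}\|v(s,x)-u^0(s,x)\|_q$, which is finite. For $t>T_0$ use \eqref{tele} with $r=t-T_0$, and apply Proposition \ref{plip} to $u^r$ and $u^0$, whose difference on $[r,t]$ is at most $C\delta+D(t)$ in $L^q$. For $t\le T_0$ use \eqref{tele} with $r=0$, and \eqref{scale1}. In both cases,
$$
[\Psi(v(t))-\Psi(u^0(t))]_{q,T_0}\le C(\delta+D(t)).
$$
By \eqref{diff}, Lemma \ref{lint} and \eqref{scale2}, $D(t)^2\le C\delta^2+C\int_0^tD(s)^2ds$. Gronwall's lemma ends the proof.\epf

We return to a coefficient $\Psi$ satisfying only (b) and (c). Let $\Psi^n$ be its convolution with a smooth, compactly supported probability density at scale $2^{-n}$. Then $\Psi^n$ is smooth, satisfies (b) and (c) with the same constants, and $\|\Psi-\Psi^n\|_\infty\le C2^{-n\gamma}$. Let $u_n$ be the solution of \eqref{mild} with coefficient $\Psi^n$. It is adapted to the filtration of $F$.

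Let $\tilde u$ be any solution with a bounded Borel coefficient $\tilde\Psi$. Proposition \ref{pcomp} applies to $\Psi^n$ and $v=\tilde u$, with $H_1=\bH$ and
$$
\varphi^r=\varphi+\cI_0[\tilde\Psi(\tilde u)1_{[0,r]}],\qquad\xi^r=\cI_r[(\tilde\Psi-\Psi^n)(\tilde u)].
$$
It gives, with $C$ independent of $n$,
\begin{equation}\label{stab}
\sup_{t,x}\|\tilde u(t,x)-u_n(t,x)\|_q\le C\|\tilde\Psi-\Psi^n\|_\infty .
\end{equation}
Taking $\tilde u=u_{n+1}$, we see that $u_n(t,x)$ converges in $L^q$ at a geometric rate, uniformly in $(t,x)$, and hence a.s.\ for each $(t,x)$. The limit $u$ has a jointly measurable version, predictable for the filtration of $F$. By Lemma \ref{lint} and the H\"older continuity of $\Psi$, it solves \eqref{mild}. Letting $n\to\infty$ in \eqref{stab} proves statement 2, and the case $\tilde\Psi=\Psi$ completes the proof of statement 1.

\step{Step 6: dependence on the data and sample paths}

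It suffices to prove moment estimates for smooth $\Psi$ with constants independent of its derivatives, since these pass to the limit.

Let $\delta=\|\varphi-\bar\varphi\|_\infty\le1$ and $D(t)=\sup_{s\le t,\,x}\|u(s,x)-\bar u(s,x)\|_q$. By the boundedness of $\Psi$, Proposition \ref{plip} and \eqref{scale1},
$$
[\Psi(u(s))-\Psi(\bar u(s))]_{q,s}\le C\big(1\wedge s^{-\bH\kappa}D(s)\big),\qquad 0<s\le T .
$$
Put $\mathcal E(t)=\int_0^t\big(1\wedge s^{-2\bH\kappa}D(s)^2\big)ds$. Lemma \ref{lint} and \eqref{scale2} give $D(t)^2\le C\delta^2+Ct^{2H}\mathcal E(t)$. Since $\bH\kappa<1$ and $2H-2\bH\kappa=2\alpha-1$,
$$
\mathcal E(t)\le C\int_0^T(1\wedge\delta^2s^{-2})\,ds+C\int_0^ts^{2\alpha-1}\mathcal E(s)\,ds .
$$
Gronwall's lemma yields $\mathcal E(T)\le C\delta$. Hence $D(T)\le C\delta^{1/2}$, which is statement 3.

For statement 4, note that $u(t,x)$ depends on $\varphi$ only through its values in the solid backward cone of $(t,x)$. We may therefore assume that $\varphi$ is globally H\"older continuous, of order $\gamma_1\in]0,1]$. Fix $\varsigma\in]0,H\wedge\alpha[$. If $|\nu|(dy)\le CG(L,x-dy)$, then, because $\beta+2\varsigma<2$,
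\begin{equation}\label{energy}
\int|\hat\nu(\xi)|^2|\xi|^{2\varsigma}\mu(\xi)\,d\xi\le C\iint\frac{G(L,dy)\,G(L,dy')}{|y-y'|^{\beta+2\varsigma}}=CL^{2(H-\varsigma)}.
\end{equation}

\noindent{\it Space increments.} Let $v(t,x)=u(t,x+x_0)$ with $|x_0|$ small, and let $\varphi^r$ be the corresponding translate of $\varphi+\cI_0[\Psi(u)1_{[0,r]}]$. Then $v$ has the form required in Proposition \ref{pcomp}. The term $\xi^r(t,x)$ is the stochastic integral over $]r,t]$ of the difference between the translate by $x_0$ of the measure $\sigma(v(s,y))G(t-s,x-dy)$ and this measure itself. By \eqref{energy} and the inequality $|e^{ix_0\cdot\xi}-1|\le2|x_0|^\varsigma|\xi|^\varsigma$,
$$
\|\xi^r(t,x)\|_q\le C|x_0|^\varsigma(t-r)^{\bH-\varsigma},\qquad\text{and}\quad\bH-\varsigma>\bH\kappa .
$$
Proposition \ref{pcomp} and statement 3 give $\|u(t,x+x_0)-u(t,x)\|_q\le C|x_0|^{\gamma_2}$, with $\gamma_2=\varsigma\wedge\frac{\gamma_1}2$.

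\smallskip
\noindent{\it Time increments.} Let $0<h\le1$. The integrals over $]t,t+h]$ contribute at most $Ch^{\bH}$ to $\|u(t+h,x)-u(t,x)\|_q$. For $s\le t$ let $\nu_s^h(dy)=\sigma(u(s,y))G(t+h-s,x-dy)$. Parametrizing the spheres by $S^2$ and using the estimate for space increments, we obtain
$$
\|\hat\nu_s^h(\xi)-\hat\nu_s^0(\xi)\|_q\le C(h^{\gamma_2}+h|\xi|).
$$
In the same way, the drift contributes at most $Ch^{\gamma_2}$. For $R\ge1$ we use the last display when $|\xi|\le R$ and \eqref{energy} when $|\xi|>R$, and find
$$
\big\|\,\|\nu_s^h-\nu_s^0\|_\cH\big\|_q\le C\big(h^{\gamma_2}R^2+R^{-\varsigma}\big).
$$
With $R=h^{-\gamma_2/4}$ this is at most a constant times a positive power of $h$. None of the exponents depends on $q$, so Kolmogorov's criterion proves statement 4. This finishes the proof of Theorem \ref{main}.\hfill$\blacksquare$

\bigskip
\noindent{\it Proof of Corollary \ref{local}:} Let $u,\bar u$ be continuous solutions, the stochastic integrals being defined by localization. Fix $R>0$ and let $\mathcal C=\{(t,x):0\le t\le T,\ |x|\le R+T-t\}$. Let $T_j$ be the first time at which $|u|\vee|\bar u|\ge j$ somewhere on the time section of $\mathcal C$, with $T_j=T$ if there is no such time. Set $\mathcal D=\{(s,y)\in\mathcal C:0<s\le T_j\}$.

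The composition $\Psi_j$ of $\Psi$ with the projection onto the closed ball of radius $j$ satisfies (b) and (c). Let $\Psi_j^n$ be its mollifications and $u_{j,n}$ the corresponding solutions. By Picard iteration, solve
$$
v=\varphi+\cI_0\big[1_{\mathcal D}\Psi_j(u)+1_{\mathcal D^c}\Psi_j^n(v)\big].
$$
For $(t,x)\in\mathcal C$, the local property of stochastic integrals gives $v(t,x)=u(t,x)$ a.s.\ on $\{t\le T_j\}$. Hence $v=\varphi+\cI_0[\Psi_j^n(v)+Y]$, where $Y=1_{\mathcal D}(\Psi_j-\Psi_j^n)(u)$ is bounded by $C_j2^{-n\gamma}$. Proposition \ref{pcomp}, with $\xi^r=\cI_r[Y]$, yields
$$
\big\|(u(t,x)-u_{j,n}(t,x))1_{\{t\le T_j\}}\big\|_2\le C_j2^{-n\gamma},\qquad(t,x)\in\mathcal C .
$$
The same bound holds for $\bar u$. Let $n$, then $j$, then $R$ tend to infinity, and use the continuity of the sample paths.\hfill$\blacksquare$

\begin{remark}
{\rm The lower bound on $\gamma$ for $\beta<1$ is used only to ensure that $\eta<\frac12$. This is what the martingale estimate \eqref{sumk} requires, since it exploits cancellations in one space direction at a time. We do not know whether pathwise uniqueness holds for $\beta<1$ and $0<\gamma\le\frac{1-\beta}{2-\beta}$. No attempt has been made to optimize the exponents in statements 3 and 4.}
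\end{remark}

\end{document}
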